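\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}\newcommand{\bc}{\mathbf c}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\SW}{SW}
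\DeclareMathOperator{\Eu}{Eu}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Quadratic relations among families Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baraglia proved that $\pi_1(\Diff(K3))$ has infinite rank, and Adachi found a relation among the Stiefel--Whitney classes of every smooth family of homotopy $K3$ surfaces. We prove that $\pi_2(\Diff(K3))$ has infinite rank, although the families Seiberg--Witten invariants over $S^3$ vanish for reasons of parity. We also prove that the relations among the generalized Miller--Morita--Mumford classes of a 4-manifold depend on its smooth structure. Both results follow from quadratic relations among families Seiberg--Witten invariants, which we obtain by localization on a moduli space of non-abelian monopoles with two spinors.
\end{abstract}

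\maketitle
\tableofcontents

\section{Introduction}

The Seiberg--Witten equations \cite{Wi} give numerical invariants of a smooth 4-manifold, one for each spin$^c$ structure. When the manifold varies in a smooth family $X\to\X\to B$, the same equations give cohomology classes on $B$, the families Seiberg--Witten invariants \cite{Ru,LL,BK}. Much of what is known about diffeomorphism groups in dimension four comes from these classes and their refinements; see the survey \cite{Ko}.

The $K3$ surface is the standard test case, and two questions recur. How large are the homotopy groups of its diffeomorphism group? Which relations among characteristic classes are forced by the smoothness of a family? The known gauge-theoretic answers examine one spin$^c$ structure at a time. We show that the invariants of different spin$^c$ structures constrain one another through their cup products, and we apply this to both questions.

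\subsection{Main results}

Here are the two applications. The relations behind them, and more precise statements, are given in Section~\ref{s:main}.

\begin{theorem}\label{t:A}
The vector space $\pi_2(\Diff(K3))\otimes\Q$ is infinite-dimensional.
\end{theorem}

An element of $\pi_2(\Diff(K3))$ is a family over $S^3$. All families Seiberg--Witten invariants of $K3$ have even degree, so none of them detects it. Our elements are Samelson products of loops of diffeomorphisms. We detect them by showing that certain cup products of invariants must vanish.

For a family $\pi\colon\X\to B$, let $p_1$ and $e$ be the Pontryagin and Euler classes of the tangent bundle along the fibers. The generalized Miller--Morita--Mumford classes are $\kappa_c=\pi_*(c)$ for $c\in\Q[p_1,e]$. They generate the \emph{tautological ring} in $H^*(B\Diff^+(X);\Q)$. Put
\[
p^+=p_1+2e,\qquad
\mathcal D=\det\bigl(\kappa_{(p^+)^{i+j+1}}\bigr)_{0\le i,j\le3}\in H^{48}(B\Diff^+(X);\Q).
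\]

\begin{theorem}\label{t:B}
The class $\mathcal D$ is nilpotent for $X=K3\#\CPb$. It is not nilpotent for $X=3\CP^2\#20\CPb$.
\end{theorem}

These two manifolds are homeomorphic by Freedman's theorem \cite{Fr}. So the tautological ring, as a quotient of the polynomial ring on the symbols $\kappa_c$, detects an exotic smooth structure. This remains true modulo nilpotent elements.

\subsection{Comparison with previous work}

Three results form the background. The first is the degree one counterpart of Theorem~\ref{t:A}.

\begin{theorem}[Baraglia \cite{Ba2}]
The group $\pi_1(\Diff(K3))$ contains a free abelian group of infinite rank as a direct summand.
\end{theorem}

Baraglia's loops come from Ricci-flat metrics. Related loops appear in work of Kronheimer \cite{Kr} and Smirnov \cite{Sm}. Auckly--Ruberman \cite{AR} found higher homotopy groups of infinite rank for manifolds with $S^2\times S^2$ summands. In these works a family is detected by its own Seiberg--Witten invariant. For a fixed simply connected manifold, this confines rational information to degrees of one parity. As far as we know, Theorem~\ref{t:A} is the first infinite rank result that gauge theory gives in the other parity. For other recent results on $\Diff(K3)$, see \cite{LX,KPT}.

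The second result, which extends a theorem of Baraglia--Konno \cite{BK}, was our starting point.

\begin{theorem}[Adachi \cite{Ad}]
For a smooth family of homotopy $K3$ surfaces, the bundle $T_B\X\oplus\pi^*\cH^+$ has a canonical spin structure. Here $\cH^+\to B$ is the bundle of self-dual harmonic 2-forms.
\end{theorem}

In particular $w_2(\Lambda^+)=\pi^*w_2(\cH^+)$, where $\Lambda^+\to\X$ is the bundle of self-dual 2-forms along the fibers. The next characteristic class of $\Lambda^+$ is its Pontryagin class $p^+$, and Theorem~\ref{t:B} comes from a constraint on this class. Tautological rings of 4-manifolds are studied in \cite{RW,GKT,Ba3}. Baraglia \cite{Ba3} derives relations from gauge theory for definite manifolds, but those relations do not depend on the smooth structure.

The third result is the source of our method.

\begin{theorem}[He--Li--Wang \cite{HLW}]
Every closed connected oriented smooth 4-manifold with $b^+>1$ has Seiberg--Witten simple type.
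\end{theorem}

Their proof uses $SU(2)\times U(1)$ equations with two spinors, whose moduli space carries a circle action. We take this idea from them, and we claim no novelty for our relations when the base is a point. We use none of their results as input. Localization on non-abelian monopole spaces goes back to Pidstrigach--Tyurin \cite{PT} and Feehan--Leness \cite{FL}. The shape of our relations is modelled on localization for Quot schemes of surfaces \cite{OP}. We also use virtual neighborhoods \cite{Ruan} and the localization formulas of \cite{AB,GP}.

\subsection{Outline of the proof}

The argument has three steps.
\begin{enumerate}
\item We couple two spinors to an $SU(2)$-connection and two abelian connections. For a large perturbation, part of the moduli space is compact up to bubbling. It carries a circle action whose fixed loci are fiber products of two Seiberg--Witten moduli spaces.
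\item The equivariant integral of $1$ is a polynomial in the equivariant parameter. Localization writes it as a sum of terms with poles, so the poles cancel. These are the quadratic relations.
\item A linear relation among our Samelson products would give a family over $S^2\times S^2$ in which the poles do not cancel. This proves Theorem~\ref{t:A}. Theorem~\ref{t:B} follows from the relations over surfaces.
\end{enumerate}
Two points need care.
\begin{itemize}
\item The lower strata of the usual Uhlenbeck compactification have codimension zero for these equations. We forget the positions of the bubbles, which makes the codimension four.
\item Fixed loci occur in the lower strata, where we have no gluing theorem. We show that such a locus contributes nothing if its virtual class is null-homologous in the abelian configuration space. To do so, we enlarge the space of perturbations until a null-homology consists of solutions.
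\end{itemize}

\subsection{Organization of the paper}

Section~\ref{s:main} states the main theorems. Section~\ref{s:eq} introduces the equations and identifies their fixed loci. Section~\ref{s:thick} constructs the space on which we localize. Section~\ref{s:proof} proves the main theorems. The compactness theorem is proved in Section~\ref{s:app}.

\section{Statement of the main theorems}\label{s:main}

Homology and cohomology have rational coefficients unless we say otherwise. Let $X$ be a closed, oriented, simply connected smooth 4-manifold with $b^+\ge3$ odd and signature $\sigma$. We label a spin$^c$ structure by \emph{half} its first Chern class $v$. Twisting by $L\in H^2(X;\Z)$ then gives $v+L$. The Dirac index and the expected dimension of the moduli space are
\[
n(v)=\tfrac12v^2-\tfrac18\sigma,\qquad d(v)=2n(v)-1-b^+ .
\]

\begin{definition}
A smooth family $X\to\X\xrightarrow{\pi}B$ is \emph{admissible} if $B$ is a closed connected oriented manifold with $H^3(B;\Z)=0$ and the monodromy on $H^2(X;\Z)$ is trivial.
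\end{definition}

Fix an admissible family with a metric along the fibers. Every $v$ and every $L$ extends over $\X$, since the obstructions lie in $H^3(B;\Z)$ \cite{Ba1}. An extension determines a class $\tilde v$ or $\tilde L$ in $H^2(\X)$.

Projecting a fixed maximal positive subspace of $H^2(X;\R)$ to $\cH^+$ trivializes and orients $\cH^+$. Every nonzero class $c$ with $c^2\ge0$ projects to a nowhere vanishing section. These classes form a connected set, so all such sections are homotopic. Let $\omega$ be one of them, rescaled to be imaginary and of unit $L^2$ norm.

For an extended spin$^c$ structure $v$ and $R$ large, consider the equations
\begin{equation}\label{e:sw}
D\phi=0,\qquad F^+=q(\phi)-R\omega .
\end{equation}
Here $F$ is half the curvature of the determinant line bundle and $q$ is the usual quadratic map. Let $\cB_v\to B$ be the space of irreducible configurations modulo gauge. Then $H^*(\cB_v)=H^*(B)[x]$, where $x$ is the hyperplane class on the projective space of spinors. Pushing $x^i$ forward along the virtual class of the moduli space gives the families Seiberg--Witten invariants \cite{LL,BK}
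\[
\SW_i(v)\in H^{2i-d(v)}(B),\qquad i\ge0 .
\]

Let $I_v\in K(B)$ be the index of the Dirac operator. Let $V_L\in K(B)$ be the index of $d+d^*\colon\Omega^0\oplus\Omega^+\to\Omega^1$ twisted by the line bundle of class $2\tilde L$. By the families index theorem,
\[
\ch I_v=\pi_*\bigl(\exp(\tilde v)\hat A\bigr),\qquad
\ch V_L=\pi_*\bigl(\exp(2\tilde L)(2+\tfrac14p^++\cdots)\hat A\bigr).
\]
Thus $\rank V_L=4L^2+1+b^+$, and
\begin{equation}\label{e:c1}
c_1(I_v)=\pi_*\Bigl(\frac{\tilde v^3}6-\frac{\tilde vp_1}{24}\Bigr),\qquad
c_1(V_L)=\pi_*\Bigl(\frac83\tilde L^3+\tilde L\Bigl(\frac{p^+}2-\frac{p_1}6\Bigr)\Bigr).
\end{equation}
For $W\in K(B)$, put $\Eu(W,y)=\sum_ic_i(W)\,y^{\rank W-i}$.

\begin{definition}
Fix extended spin$^c$ structures $\lambda_1,\lambda_2$. For $L\in H^2(X;\Z)$, choose an extension and put
\[
v_1=\lambda_1+L,\qquad v_2=\lambda_2-L .
\]
Define a linear functional on $H^*(B)[x_1,x_2]$ by
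\[
\langle c\,x_1^ix_2^j\rangle_L=\int_Bc\,\SW_i(v_1)\SW_j(v_2).
\]
We call $L$ \emph{essential} if this functional is nonzero. Finally put
\[
K_L=\frac{\Eu(V_L,\,u+x_1-x_2)}{\Eu(I_{v_1-2L},\,x_2-u)\,\Eu(I_{v_2+2L},\,x_1+u)},
\]
expanded in descending powers of the variable $u$.
\end{definition}

\begin{theorem}[Quadratic relations]\label{t:Q}
Let $k\in\Z$. Suppose that no essential class has $L^2>-k$, and that only finitely many have $L^2=-k$. Then, for some choice of signs,
\[
\sum_{L^2=-k}\pm\langle K_L\rangle_L\in\Q[u].
\]
\end{theorem}

The signs will not matter, since only one term is nonzero in each application.

We now make Theorem~\ref{t:A} precise. A \emph{root} is a class $\delta\in H^2(K3;\Z)$ with $\delta^2=-2$. Let $\cT$ be a component of the space of unit volume Ricci-flat metrics on $K3$ modulo the diffeomorphisms that act trivially on cohomology. By the Torelli theorem, $\cT$ is the Grassmannian of positive 3-planes in $H^2(K3;\R)$ with the codimension three submanifolds $\delta^\perp$ removed. It is simply connected and carries a universal family with Ricci-flat fibers; see \cite{Ba2,GKT}. A small sphere linking $\delta^\perp$ at a generic point defines $\gamma_\delta\in\pi_2(\cT)$. We use the same symbol for its image in $\pi_2(B\Diff(K3))$.

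\begin{theorem}\label{t:A2}
Fix a root $\alpha$. Let $\beta$ range over the roots such that $\alpha\cdot\beta\ge3$ and $\alpha,\beta$ span a primitive sublattice. Then the Whitehead products
\[
[\gamma_\alpha,\gamma_\beta]\in\pi_3(B\Diff(K3))\otimes\Q
\]
are linearly independent.
\end{theorem}

\begin{remark}
Take two orthogonal hyperbolic planes with standard bases $f_1,f_2$ and $f_1',f_2'$. Put $\alpha=f_1-f_2$ and $\beta=mf_2+f_1'-f_2'$. These roots satisfy the hypotheses for every $m\ge3$. Hence Theorem~\ref{t:A2} implies Theorem~\ref{t:A}.
\end{remark}

The last statement is the constraint behind Theorem~\ref{t:B}.

\begin{theorem}\label{t:B2}
Let $\X\to B$ be a smooth family with fiber $K3\#\CPb$ over a connected CW complex, with trivial monodromy on $H^2$. Then $p^+$ lies in a subalgebra of $H^*(\X)$ that is a free $H^*(B)$-module of rank three. In particular, $\mathcal D=0$ in $H^*(B)$.
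\end{theorem}

\section{Monopoles with two spinors}\label{s:eq}

In this section and the next, we fix an admissible family and the data $\lambda_1,\lambda_2,k$. Unmarked norms are $L^2$ norms. Constants $C$ and $c>0$ do not depend on $R$ in this section.

\subsection{The equations}

Let $S_i^\pm$ be the spinor bundles of $\lambda_i$, and fix smooth families of reference spin$^c$ connections. A \emph{configuration} $\bc$ consists of
\begin{itemize}
\item a point $b\in B$, and an $SU(2)$-bundle $E\to\X_b$ with a connection $A$;
\item spin$^c$ connections $A_1,A_2$ that differ from the reference connections by coclosed 1-forms $a_1,a_2$;
\item spinors $\Phi_i\in\Gamma(S_i^+\otimes E)$ for $i=1,2$, and a form $\xi\in i\cH_b^+$.
\end{itemize}
We take configurations up to isomorphism of $E$. No $SU(2)$-bundle over the total space $\X$ is needed.

Put $\Phi=(\Phi_1,\Phi_2)$ and $\mathfrak g=\mathfrak{su}(E)\oplus i\R\oplus i\R$. Give $\mathfrak g$ the invariant metric in which $\mathrm{diag}(i,-i)$ and $i$ have length one. Let $F=(F_A,F_1,F_2)$, where $F_i$ is half the curvature of $\det A_i$. An element $\zeta\in\Lambda^+\otimes\mathfrak g$ acts on $\Phi$ through Clifford multiplication. Define $\mu=(\mu_0,\mu_1,\mu_2)$ by $\langle\mu(\Phi),\zeta\rangle=\langle\zeta\cdot\Phi,\Phi\rangle$. We normalize $q$ in the same way. The Weitzenb\"ock formula gives
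\begin{equation}\label{e:W}
\langle D^*D\Phi,\Phi\rangle=\langle\nabla^*\nabla\Phi,\Phi\rangle+\tfrac14\mathrm{scal}\,|\Phi|^2+\langle F^+,\mu(\Phi)\rangle .
\end{equation}
Our equations are
\begin{equation}\label{e:main}
D\Phi=0,\qquad F^+=\mu(\Phi)-\eta,\qquad \eta=(0,\ R\omega+\xi,\ R\omega-\xi).
\end{equation}
Note that $\xi$ is one of the unknowns.

The torus $T=U(1)^2/\{\pm1\}$ acts by $(\Phi_1,\Phi_2)\mapsto(z_1\Phi_1,z_2\Phi_2)$. Let $\Delta\subset T$ be the circle $z_1=z_2$, and let $S\subset T$ be the circle $z_1z_2=1$.

Suppose that $\Phi_1$ and $\Phi_2$ are both nonzero. We call $\bc$ \emph{aligned} if both spinors take values in the same parallel line subbundle of $E$. We call $\bc$ \emph{split of class $L$} if there is a parallel orthogonal splitting $E=\cL\oplus\cL^{-1}$ with $c_1(\cL)=L$, such that $\Phi_1$ takes values in $\cL$ and $\Phi_2$ in $\cL^{-1}$. In that case $c_2(E)=-L^2$. A parallel automorphism of $E$ other than $\pm1$ splits $E$ into eigenlines. Hence the stabilizer of $\bc$ in $T$ is $\Delta$ if $\bc$ is aligned, $S$ if $\bc$ is split, and trivial otherwise.

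\begin{lemma}\label{l:alg}
At any point, if $\mu_0(\Phi)=0$ and $\Phi\ne0$, then $\mu_1=\pm\mu_2\ne0$. In particular $|\mu(\Phi)|\ge c|\Phi|^2$ for all $\Phi$.
\end{lemma}

\begin{proof}
Identify the two spinor spaces with a single $S^+$. The endomorphism $H=\Phi_1\Phi_1^*+\Phi_2\Phi_2^*$ of $S^+\otimes E$ is nonnegative and has rank at most two. The condition $\mu_0=0$ says that
\[
H=h_0+h\otimes1+1\otimes h',
\]
with $h_0$ a scalar and $h,h'$ traceless and Hermitian. Let $\pm a$ and $\pm a'$ be the eigenvalues of $h$ and $h'$. The eigenvalues of $H$ are $h_0\pm a\pm a'$, and the two smallest vanish. So $aa'=0$.

Thus $H$ is a multiple of the orthogonal projection onto a plane $S^+\otimes w$ or $\phi\otimes E$. The spinors $\Phi_1,\Phi_2$ are orthogonal vectors of equal length in this plane. In the first case $\mu_1=-\mu_2\neq0$, and in the second $\mu_1=\mu_2\neq0$. The last assertion follows by homogeneity.
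\end{proof}

\subsection{Large perturbations}

\begin{proposition}\label{p:large}
For $R$ large, every solution of \eqref{e:main} with $\|\xi\|\le R/2$, on any bundle $E$, satisfies
\[
\|F^+\|^2\le CR,\qquad cR\le\|\Phi_i\|^2\le CR,\qquad \|\xi\|<R/4,
\]
and is not aligned.
\end{proposition}

\begin{proof}
Integrate \eqref{e:W} and substitute $\mu=F^++\eta$. Since $\eta$ is harmonic, $\int\langle F^+,\eta\rangle$ is computed by the classes $\lambda_i$ and is $O(R)$. Hence $\|F^+\|^2\le CR+C\|\Phi\|^2$. Lemma~\ref{l:alg} gives
\[
\|\Phi\|^2\le C\|\mu\|\le C(\|F^+\|+R).
\]
The two upper bounds follow.

The harmonic part of $\mu_i$ has norm at least $R/2-C$ and at most $C\|\Phi_i\|^2$. This gives the lower bound. For an aligned solution,
\[
\|F_A^+\|=\|\mu_1+\mu_2\|=\|F_1^++F_2^++2R\omega\|,
\]
which contradicts $\|F^+\|^2\le CR$.

Suppose that the bound on $\xi$ fails for a sequence of solutions with $R\to\infty$. We may assume that the base points converge and that $\xi/R\to\xi_\infty\ne0$. Put $\Psi=\Phi/\sqrt R$. Then
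\[
|\mu_0(\Psi)|\to0,\qquad\mu_1(\Psi)\to\omega+\xi_\infty,\qquad\mu_2(\Psi)\to\omega-\xi_\infty
\]
in $L^2$, and hence almost everywhere along a subsequence. At a point of convergence, $\Psi$ is bounded by Lemma~\ref{l:alg}. The same lemma then gives $\omega+\xi_\infty=\pm(\omega-\xi_\infty)$ at that point. So $|\omega|\,|\xi_\infty|=0$ almost everywhere. This is impossible, because a nonzero harmonic form is nonzero on a dense open set \cite{Ar}.
\end{proof}

\subsection{Split solutions}

Let $\cB_L$ be the space of split configurations of class $L$, modulo $\Delta$. Such a configuration is given by $\xi$, a connection on $\cL$, and two irreducible abelian configurations $(B_i,\phi_i)$ for the spin$^c$ structures $v_i$. Therefore
\[
\cB_L\simeq\cB_{v_1}\times_B\cB_{v_2},\qquad H^*(\cB_L)=H^*(B)[x_1,x_2].
\]
The equations \eqref{e:main} restrict to a Fredholm section over $\cB_L$. Let $M_L$ be its zero set.

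Fix a norm on $H^2(X;\R)$. For a split solution with $L^2\ge-k$ and $\|\xi\|\le R/2$, Proposition~\ref{p:large} bounds the self-dual part of $L$ by $C\sqrt R$. So there is a constant $C_1>0$ such that $L$ belongs to the finite set
\[
\Lambda_R=\{L\in H^2(X;\Z): L^2\ge-k,\ |L|\le C_1\sqrt R\}.
\]

\begin{proposition}\label{p:split}
Let $R$ be large and $L\in\Lambda_R$. Then $M_L$ is compact, and $\|\xi\|<R/4$ on it. Its virtual class in $H_*(\cB_L)$ is the functional $\pm\langle\,\cdot\,\rangle_L$.
\end{proposition}

\begin{proof}
Put $q_i=q(\phi_i)$. For $r\in[0,1]$, consider the two Dirac equations together with
\begin{align*}
F_{B_1}^+&=q_1+r(q_1-q_2)-R\omega-r\xi,\\
F_{B_2}^+&=q_2-r(q_1-q_2)-R\omega+r\xi,\\
F_\cL^+&=r(q_1-q_2)+(1-r)\xi .
\end{align*}
At $r=1$ these are the equations for $M_L$.

Let $\Pi$ denote harmonic projection. The left sides have harmonic parts of size $O(\sqrt R)$. Hence both
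\[
(1+2r)\Pi(q_1-q_2)-2r\xi\qquad\text{and}\qquad r\,\Pi(q_1-q_2)+(1-r)\xi
\]
are $O(\sqrt R)$. The determinant of this linear system is $1+r$. It follows that $\xi=O(\sqrt R)$ and $\Pi q_i=R\omega+O(\sqrt R)$. In particular, neither spinor vanishes.

In the sum of the two Weitzenb\"ock formulas, the quartic term is
\[
|q_1|^2+|q_2|^2+r|q_1-q_2|^2 .
\]
So the maximum principle bounds the spinors, and the usual argument shows that the solutions for all $r\in[0,1]$ form a compact set. The virtual class is therefore independent of $r$.

At $r=0$ we have the fiber product of the equations \eqref{e:sw} for $v_1$ and $v_2$, and the linear equation $F_\cL^+=\xi$. The latter has a unique solution up to gauge, which is regular. The product formula for virtual classes completes the proof.
\end{proof}

From now on, we fix $R$ so large that these two propositions hold and that $\Lambda_R$ contains all essential classes with $L^2=-k$.

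\section{Construction of a thickened moduli space}\label{s:thick}

Let $\cC_l$ be the space of configurations with $c_2(E)=l$ and $\Phi_1\ne0$. Such configurations have no automorphisms. Differential arguments take place in local trivializations of the family and in Sobolev completions of high order. There $\cC_l$ is a Hilbert manifold, and \eqref{e:main} defines a $T$-equivariant Fredholm section $f$. All solutions that we meet are smooth.

Raising $l$ by one adds $8$ to the index of the anti-self-duality operator and subtracts $2$ from the real index of each Dirac operator. So the index of $f$ is $4l$ plus a constant.

The determinant line of $f$ is oriented. Indeed, the Dirac operators are complex, and the abelian equations and $\xi$ contribute powers of $\det\cH^+$. The anti-self-duality operator is canonically oriented by the orientation of $\cH^+$ \cite[\S5.4, \S7.1]{DK}.

\subsection{A topology that forgets the bubbles}

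We regard $E$ as a quaternionic line bundle. For a smooth section $\theta$ of $(S_1^+)^*\to\X$, put
\[
s_\theta=(\nabla_A^*\nabla_A+1)^{-1}\,\theta(\Phi_1)\in\Gamma(E).
\]
Fix a countable dense set $\Theta$ of such sections $\theta$.

\begin{lemma}\label{l:zero}
If $\Phi_1\ne0$, then the sections $s_\theta$, $\theta\in\Theta$, have no common zero.
\end{lemma}

\begin{proof}
Fix a point $p$. The Green kernel $G(p,\cdot)$ is quaternionic linear, so it is invertible wherever it is nonzero. By unique continuation \cite{Ar}, it is nonzero on a dense open set. Choose $p'\ne p$ at which both $G(p,p')$ and $\Phi_1(p')$ are nonzero. Then $s_\theta(p)\ne0$ for a suitable $\theta$ supported near $p'$, and hence for some $\theta\in\Theta$.
\end{proof}

Using the Hermitian and symplectic forms of $E$, pair each $s_\theta$ with $s_{\theta'}$, $\nabla_As_{\theta'}$, $\Phi_1$ and $\Phi_2$. The results are sections of bundles that do not depend on $E$. Integrate these, and also $a_1,a_2,\xi$, against countable dense sets of smooth test sections defined over $\X$. Add the functions $\|\Phi_i\|^2$ and the coordinates of an embedding of $B$ in Euclidean space. We obtain countably many functions
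\[
g_m\colon\bar\cC=\coprod_{l\le k}\cC_l\longrightarrow\C .
\]
Each is smooth on every $\cC_l$ and transforms under a character of $T$.

These functions separate points. Indeed, if two configurations give the same values, then by Lemma~\ref{l:zero} matching their sections $s_\theta$ defines an isomorphism of the two bundles. It preserves the connections and the spinors. We give $\bar\cC$ the coarsest topology in which all $g_m$ are continuous. This topology is metrizable, and $T$ acts continuously.

\subsection{Perturbations}

Let $\Theta_0\subset\Theta$ be a finite set that spans $(S_1^+)^*$ at every point. Let $\cP$ be the space of collections $\rho$ of smooth sections over $\X$ of the following kinds:
\[
\psi_{i\theta},\psi_{i\theta}'\in\Gamma(S_i^-),\qquad
\nu_\theta\in\Gamma(\Lambda^+\otimes\operatorname{Im}\mathbb H),\qquad
\nu_i\in\Gamma(i\Lambda^+),
\]
for $i=1,2$ and $\theta\in\Theta_0$. Define an element $\iota_\bc(\rho)$ of the target of $f$ as follows. Its components in the Dirac equations, in the equation for $F_A$, and in the equations for $F_i$ are respectively
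\[
\sum_\theta\bigl(\psi_{i\theta}\otimes s_\theta+\psi'_{i\theta}\otimes js_\theta\bigr),\qquad
\sum_\theta s_\theta\,\nu_\theta\,s_\theta^*,\qquad \nu_i .
\]
The torus $T$ acts linearly on $\cP$, with finitely many weights, so that $\iota$ is equivariant. The map $\iota_\bc$ is pointwise surjective wherever some $s_\theta$ with $\theta\in\Theta_0$ is nonzero. We study the equation
\begin{equation}\label{e:pert}
f(\bc)=\iota_\bc(\rho).
\end{equation}
The added term changes the linearization by a compact operator. The next proposition is proved in Section~\ref{s:app}.

\begin{proposition}\label{p:cpt}
Let $\bc_n\in\bar\cC$ solve \eqref{e:pert} for $\rho_n$, where $\rho_n\to\rho$ in $C^\infty$. Suppose that $\|\Phi\|$, $\|\xi\|$ and $\|\Phi_1\|^{-1}$ are bounded along the sequence. Then a subsequence lies in a single $\cC_l$ and converges in $\bar\cC$ to a solution for $\rho$. The limit lies in some $\cC_{l'}$ with $l'\le l$. If $l'=l$, then the convergence is $C^\infty$ up to gauge. This is always the case if the $\bc_n$ are split.
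\end{proposition}

\subsection{The fixed loci}

Let $P\subset\cP$ be a finite-dimensional $T$-invariant subspace. A solution $(\bc,y)\in\cC_l\times P$ of $f(\bc)=\iota_\bc(y)$ is \emph{regular} if the linearization in $(\bc,y)$ is surjective. Define
\[
\cF_L=\{\text{regular solutions }(\bc,y):\ \bc\text{ split of class }L,\ y\in P^S\}/\Delta .
\]
This is an oriented manifold. On it, $y$ is a section of an oriented vector bundle with fiber $P^S$.

Suppose that all points of $M_L\times\{0\}$ are regular. Then the zero set of $y$ is the compact set $M_L$, and the Thom class pulls back to a class
\[
\tau_L\in H^*_c(\cF_L).
\]
Its Poincar\'e dual in $H_*(\cF_L)$ maps to the virtual class of $M_L$ in $H_*(\cB_L)$. This is the usual construction of the virtual class by finite-dimensional stabilization \cite{Ruan}. It is compatible with enlarging $P$.

The following lemma takes the place of a gluing theorem.

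\begin{lemma}\label{l:key}
We can choose $\Theta_0$ and $P$ so that the following hold for all $L\in\Lambda_R$.
\begin{enumerate}
\item All points of $M_L\times\{0\}$ are regular.
\item If $L$ is not essential, then $\tau_L=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Lambda_R$ is finite, and both properties persist when $\Theta_0$ and $P$ are enlarged. So we may treat one class $L$. Sobolev completion does not change weak homotopy types, and we use smooth configurations with the $C^\infty$ topology.

Let $\cO\subset\cB_L$ be the open set where the $s_\theta$, $\theta\in\Theta_0$, have no common zero. By Lemma~\ref{l:zero}, these sets exhaust $\cB_L$ as $\Theta_0$ grows. We choose $\Theta_0$ so that $M_L\subset\cO$. On $\cO$ the map $\iota_\bc$ is surjective. Since $M_L$ is compact, some subspace $P_0$ satisfies (1).

Now let $L$ be inessential. By Proposition~\ref{p:split}, its virtual class vanishes in $H_*(\cB_L)$. After enlarging $\Theta_0$, it vanishes in $H_*(\cO)$. Put
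\[
\cU=\{(\bc,\rho):[\bc]\in\cO,\ \rho\in\cP^S,\ f(\bc)=\iota_\bc(\rho)\}/\Delta .
\]
The fibers of $\cU\to\cO$ are convex. This map also has a continuous section: apply to $f(\bc)$ the pointwise right inverse of $\iota_\bc$ of least norm, and extend the result from $\X_b$ to $\X$ using local trivializations and a partition of unity on $B$. Both operations are equivariant. Hence $\cU\to\cO$ is a homotopy equivalence.

Let $z$ be a cycle dual to $\tau_L$ for the subspace $P_0$. Then $z$ bounds a chain in a compact set $K\subset\cU$. It remains to move $K$ into $\cF_L$ for some larger $P$, keeping $z$ fixed.

By compactness, there is a finite-dimensional invariant subspace $P_1\supset P_0$ with the following property. At each point of $K$, the linearization of \eqref{e:pert} is surjective on the sum of $P_1$ and the configuration directions over the given point $b$. Let $\Pi_1$ be the $L^2$ projection onto $P_1$. Let $\Pi_{\le N}$ be the spectral projection of a $T$-invariant Laplacian on $\cP$. Put
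\[
\Pi'=\Pi_1+\Pi_{\le N}(1-\Pi_1).
\]
This operator is equivariant, has finite rank, and is the identity on $P_1$. As $N\to\infty$, it converges to the identity uniformly on compact subsets of $\cP$. Let $P$ be its image.

For $(\bc,\rho)\in K$, move $\rho$ along the segment to $\Pi'\rho$. If $N$ is large, the implicit function theorem restores the equation by a small correction of $\bc$ and a small correction of $\rho$ in $P_1^S$. Take the correction orthogonal to the kernel of the linearization. It is then unique and continuous, and it vanishes where $\Pi'\rho=\rho$. So this homotopy fixes $z$. Its endpoint has $\rho\in P^S$ and is regular, since surjectivity is an open condition. Thus $z$ bounds in $\cF_L$, and $\tau_L=0$ by Poincar\'e duality.
\end{proof}

We fix $\Theta_0$ and $P$ as in Lemma~\ref{l:key}.

\subsection{Transversality away from the fixed loci}

Suppose that $\bc$ has trivial stabilizer. Since the $g_m$ separate points, the point $(g_1,\dots,g_m)(\bc)\in\C^m$ has trivial stabilizer for large $m$. Consider maps
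\[
\chi\circ(g_1,\dots,g_m)\colon\bar\cC\to\cP ,
\]
where $\chi$ is smooth and equivariant, takes values in a finite-dimensional subspace, and has compact support in the set where $T$ acts freely. We can choose countably many such maps $\sigma_1,\sigma_2,\dots$ whose values span a dense subspace of $\cP$ at each $\bc$ with trivial stabilizer.

For $t\in\ell^2$, put $\rho_t=\sum_jt_j\varepsilon_j\sigma_j$. We take the weights $\varepsilon_j>0$ to decrease so fast that the series converges uniformly in $\cP$, and that all its derivatives converge locally uniformly on each $\cC_l$. Then $\rho_t$ is continuous on $\bar\cC$ and takes values in a compact subset of $\cP$. It vanishes to infinite order at split configurations. Consider the equation
\begin{equation}\label{e:thick}
f(\bc)=\iota_\bc\bigl(y+\rho_t(\bc)\bigr),\qquad(\bc,y)\in\bar\cC\times P .
\end{equation}

\begin{lemma}\label{l:trans}
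For generic $t$, the linearization of \eqref{e:thick} is surjective at every solution for which $\bc$ has trivial stabilizer.
\end{lemma}

\begin{proof}
By the Sard--Smale theorem, it suffices to prove surjectivity when $t$ is also allowed to vary. Let $\zeta$ annihilate the image. Then $\zeta$ annihilates $\iota_\bc(\cP)$. It therefore lies in the cokernel of the linearization of \eqref{e:pert} for fixed $\rho$. Together with gauge fixing, this is an elliptic pseudodifferential operator, so $\zeta$ is smooth. Moreover $\zeta$ vanishes wherever some $s_\theta$ with $\theta\in\Theta_0$ is nonzero.

We claim that this set is dense. If all these $s_\theta$ vanish on an open set, then so does $\Phi_1$, because $\Theta_0$ spans. Apply $D^*$ to the first Dirac equation and use the equations defining the $s_\theta$. We find that $U=(\Phi_1,(s_\theta)_{\theta\in\Theta_0})$ satisfies
\[
|\nabla^*\nabla U|\le C(|U|+|\nabla U|).
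\]
Unique continuation \cite{Ar} gives $\Phi_1=0$, a contradiction. Hence $\zeta=0$.
\end{proof}

Take the solutions of \eqref{e:thick} and delete those for which
\begin{itemize}
\item $\Phi_2=0$, or $\bc$ is aligned; or
\item $\bc$ is split, and either its class is not in $\Lambda_R$ or $(\bc,y)$ is not regular.
\end{itemize}
The deleted set is closed. For the second kind of point, this uses the last sentence of Proposition~\ref{p:cpt}. The circle $\Delta$ acts freely on what remains. Let $\cY$ be the quotient, with the action of the circle $\mathbb S=T/\Delta$. On $\cY$, the variable $y$ is an equivariant section of an oriented vector bundle with fiber $P$.

\begin{proposition}\label{p:Y}
For small generic $t$, the following hold.
\begin{enumerate}
\item The space $\cY$ is locally compact and metrizable. It is a finite union of manifolds $\cY_l$, $l\le k$, of dimensions $\mathsf d-4(k-l)$ for some $\mathsf d$. The union of the $\cY_l$ with $l\le l_0$ is closed for each $l_0$, and $\cY_k$ is oriented.
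\item The fixed set of $\mathbb S$ is the topological disjoint union $\cF=\coprod_{L\in\Lambda_R}\cF_L$. The action is free elsewhere.
\item The zero set of $y$ has a compact, open, invariant subset $Z$ such that $Z\cap\cF_L=M_L$ for all $L\in\Lambda_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $\|\Phi_i\|$, $\|\xi\|$ and $|y|$ are continuous. So Proposition~\ref{p:cpt} gives local compactness. It also gives the closure relations, and shows that each stratum has its usual topology. The strata are manifolds by Lemma~\ref{l:trans} and by the deletion of irregular split solutions. This proves (1).

Statement (2) follows from the description of stabilizers in Section~\ref{s:eq}, since $\rho_t$ vanishes to infinite order at split configurations.

For (3), let $\mathcal N\subset\bar\cC$ be given by
\[
\|\xi\|\le R/2,\qquad \tfrac12cR\le\|\Phi_i\|^2\le2CR,
\]
with the constants of Proposition~\ref{p:large}. The solutions of \eqref{e:thick} in $\mathcal N\times\{0\}$ form a compact set. For $t=0$ they satisfy these inequalities strictly and are not aligned. By Proposition~\ref{p:cpt}, the same holds for small $t$. The split ones do not depend on $t$. By Proposition~\ref{p:split} they form the sets $M_L$ for $L\in\Lambda_R$, and these are regular. So no solution in $\mathcal N\times\{0\}$ has been deleted, and we let $Z$ be their image in $\cY$.
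\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{The quadratic relations}

\begin{proof}[Proof of Theorem~\ref{t:Q}]
We use sheaf cohomology with compact supports and write $H^*_{\mathbb S}(\mathrm{pt})=\Q[u]$. The complement of $\cY_k$ in $\cY$ has cohomological dimension at most $\mathsf d-4$. Hence $H^{\mathsf d}_c(\cY)\cong H_c^{\mathsf d}(\cY_k)$, and the orientation of $\cY_k$ defines an integral on $\cY$. The same applies to the spaces $\cY\times_{\mathbb S}S^{2N+1}$ over $\CP^N$. So we obtain a $\Q[u]$-linear map
\[
\textstyle\int\colon H^*_{c,\mathbb S}(\cY)\to\Q[u].
\]
Pull back the equivariant Thom class by $y$ and keep the part supported on $Z$. This gives a class $\tau\in H^*_{c,\mathbb S}(\cY)$, and $\int\tau$ is a polynomial in $u$.

The action on $\cY\setminus\cF$ is free with finite-dimensional quotient. Therefore restriction is an isomorphism
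\[
H^*_{c,\mathbb S}(\cY)[u^{-1}]\cong\bigoplus_{L\in\Lambda_R}H_c^*(\cF_L)[u,u^{-1}].
\]
It follows that $\int\tau$ is a sum of contributions, each depending linearly on one restriction $\tau|_{\cF_L}$. Let $P'$ be the bundle on $\cF_L$ formed by the nontrivial $S$-weights of $P$. Then
\[
\tau|_{\cF_L}=\tau_L\cdot e(P').
\]
By Lemma~\ref{l:key}, an inessential class contributes zero, whichever stratum contains $\cF_L$.

An essential class in $\Lambda_R$ has $L^2=-k$ by hypothesis. So $\cF_L$ is a closed submanifold of $\cY_k$. Let $N_L$ be its normal bundle. By \cite{AB}, its contribution is
\[
\int_{\cF_L}\tau_L\,e(P')/e(N_L).
\]
The virtual bundle $N_L-P'$ is the index of the moving part of the linearization of $f$. We may discard lower order terms to compute it. There are three pieces:
\begin{itemize}
\item the component of $\Phi_1$ in $\cL^{-1}$;
\item the component of $\Phi_2$ in $\cL$;
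\item the off-diagonal part of $A$, which has values in $\cL^2$.
\end{itemize}

Let $\mathbb S$ act by rotating $\Phi_2$ with weight $u$. The tautological spinors $\phi_1$ and $\phi_2$ are invariant sections of the spinor bundles twisted by $x_1$ and $x_2$. Hence the universal versions of $\cL$ and $\cL^{-1}$ are twisted by $x_1$ and $x_2-u$. The three pieces are then $I_{v_1-2L}$ twisted by $x_2-u$, $I_{v_2+2L}$ twisted by $x_1+u$, and $-V_L$ twisted by $u+x_1-x_2$. So $e(P')/e(N_L)=\pm K_L$. By Proposition~\ref{p:split}, the contribution is $\pm\langle K_L\rangle_L$.
\end{proof}

\subsection{Whitehead products}

Let $X=K3$, so that $n(v)=v^2/2+2$ and $d(v)=v^2$. The degree zero invariant is $\pm1$ for $v=0$ and vanishes for all other $v$ \cite{Wi}. For $v\ne0$, write $\zeta(v)\in H^2(B)$ for the invariant $\SW_i(v)$ of degree two, and put $\zeta(v)=0$ if there is none. This class does not depend on the extension of $v$. For roots $v$, the next lemma is due to Baraglia \cite{Ba2}.

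\begin{lemma}\label{l:ein}
Consider the family over $S^2$ defined by $\sum n_\delta\gamma_\delta\in\pi_2(\cT)$, where the roots $\delta$ are distinct up to sign. Let $v\ne0$. If $v=\pm\delta$ for one of these roots, then $\int\zeta(v)=\pm n_\delta$. Otherwise $\zeta(v)=0$.
\end{lemma}

\begin{proof}
If $v^2\le-4$, there is no invariant of degree two. Otherwise the self-dual part $v^+$ is nowhere zero on $\cT$. Since the metrics are scalar-flat, the unperturbed equations then have no solutions. So the invariants vanish in the chamber of the zero perturbation, which is given by the section $\pm v^+$ of $\cH^+$.

If $v^2\ge0$, this section is homotopic to $\omega$, and $\zeta(v)=0$. If $v^2=-2$, then $n(v)=1$. The wall-crossing formula \cite{LL,BK} says in this case that $\int\zeta(v)$ is, up to sign, the degree of $v^+/|v^+|\colon S^2\to S^2$. This degree is the linking number with $v^\perp$.
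\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A2}]
Suppose that there is a nontrivial relation. After multiplying by an integer, we have
\[
\Bigl[\gamma_\alpha,\ \sum_\beta n_\beta\gamma_\beta\Bigr]=0\quad\text{in }\pi_3(B\Diff(K3)).
\]
So there is a smooth family over $B=S^2\times S^2$ whose restrictions to the two axes are given by $\gamma_\alpha$ and $\sum n_\beta\gamma_\beta$. This family is admissible. Fix $\beta$ with $n_\beta\ne0$. Put $m=\alpha\cdot\beta\ge3$ and $w=\alpha+\beta$, so that $w^2=2m-4$. Lemma~\ref{l:ein} gives
\[
\int_B\zeta(\alpha)\zeta(\beta)=\pm n_\beta,\qquad\zeta(w)=0 .
\]

Since $\alpha,\beta$ span a primitive sublattice, there is a class $L_0$ with
\[
L_0\cdot\alpha=-1,\qquad L_0\cdot\beta=1 .
\]
The orthogonal complement of $\alpha,\beta$ is even and indefinite of rank 20, and its discriminant group has at most two generators. It therefore splits off a hyperbolic plane \cite[Corollary 1.13.5]{Ni}. By changing the component of $L_0$ in that plane, we arrange that $L_0^2=0$. We apply Theorem~\ref{t:Q} with
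\[
\lambda_1=\alpha-L_0,\qquad\lambda_2=\beta+L_0,\qquad k=0 .
\]

Let $L$ be essential. Then $v_1+v_2=w$. If $v_1$ and $v_2$ are both nonzero, then $\zeta(v_1)\zeta(v_2)\ne0$. By Lemma~\ref{l:ein}, one of them is $\pm\alpha$ and the other is a root. The class $w+\alpha$ has square $4m-10>0$, so it is not a root. Only four possibilities remain.
\[
\begin{array}{c|c|c|c|c}
(v_1,v_2)&L&L^2&n(v_1-2L)&n(v_2+2L)\\\hline
(\alpha,\beta)&L_0&0&3&3\\
(w,0)&L_0+\beta&0&4-m&2\\
(0,w)&L_0-\alpha&0&2&4-m\\
(\beta,\alpha)&L_0+\beta-\alpha&-2m&&
\end{array}
\]
So the hypothesis of Theorem~\ref{t:Q} holds, and only the first three rows enter. In each of them $\rank V_L=4$.

In the second row, $\SW_i(w)$ has degree $2i-2m+4$ and vanishes in degrees zero and two. Hence $\langle\,\cdot\,\rangle_L$ only sees the coefficient of $x_1^m$, after $x_2$ and $H^{>0}(B)$ are set to zero. Under this substitution,
\[
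K_L=\pm\frac{(u+x_1)^4}{u^{4-m}(u+x_1)^2}=\pm u^{m-4}(u+x_1)^2 .
\]
Since $m\ge3$, the coefficient of $x_1^m$ is zero. In the third row we find $\pm u^{m-4}(u-x_2)^2$ in the same way, and the coefficient of $x_2^m$ is zero.

In the first row, the functional only sees the constant term. Thus
\[
\langle K_{L_0}\rangle_{L_0}=\pm u^{4-3-3}\int_B\zeta(\alpha)\zeta(\beta)=\pm n_\beta\,u^{-2}.
\]
This is not a polynomial, which contradicts Theorem~\ref{t:Q}.
\end{proof}

\subsection{Tautological classes}

Let $X=K3\#\CPb$. Let $\epsilon$ be the exceptional class and put $h=\epsilon/2$. By the blow-up formula \cite{FS}, the degree zero invariant is $\pm1$ for $v=\pm h$ and vanishes otherwise. We have $n(\pm h)=2$ and $d(\pm h)=0$.

\begin{lemma}\label{l:surf}
For an admissible family with fiber $X$ over a surface, $\epsilon$ has a lift $\tilde\epsilon\in H^2(\X)$ such that
\begin{equation}\label{e:two}
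\pi_*\bigl(\tilde L\,(p^+-\tilde\epsilon^2)\bigr)=0,\qquad
\pi_*(\tilde\epsilon\,\tilde L\,\tilde L')=0
\end{equation}
for all lifts $\tilde L,\tilde L'$ of classes orthogonal to $\epsilon$.
\end{lemma}

\begin{proof}
Both expressions are independent of the lifts $\tilde L$ and $\tilde L'$, because $p^+[X]=\epsilon^2=-1$. We may assume that the classes are integral.

Twisting the extension of $h$ by a line bundle from $B$ shifts $x$ by a class in $H^2(B)$. Since $\SW_0(h)=\pm1$, we can choose the extension so that $\SW_1(h)=0$. Put $\tilde\epsilon=2\tilde h$, and give $-h$ the conjugate extension. Conjugation replaces $\omega$ by $-\omega$, which is homotopic to $\omega$. So $\SW_1(-h)=0$ as well.

Fix $L_0\perp\epsilon$. For each of the two signs, apply Theorem~\ref{t:Q} with
\[
\lambda_1=h-L_0,\qquad\lambda_2=\pm h+L_0,\qquad k=-L_0^2 .
\]
Since $B$ is a surface, an essential class must have $v_1$ or $v_2$ in $\{h,-h\}$. This forces $L\in\{L_0,L_0+\epsilon,L_0-\epsilon\}$. The last two classes have square $-k-1$, so only $L_0$ enters.

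For $L_0$ we have $(v_1,v_2)=(h,\pm h)$. The bundle $V_{L_0}$ has rank $4L_0^2+4$, and both Dirac indices are $2L_0^2+2$. Hence $\langle K_{L_0}\rangle_{L_0}$ is a multiple of $u^{-1}$, and it must vanish. The terms linear in $x_1,x_2$ integrate to zero by our normalization. What remains is
\[
c_1(V_{L_0})+c_1(I_{h-2L_0})-c_1(I_{\pm h+2L_0})=0 .
\]
Substitute \eqref{e:c1}. For the upper sign we get
\[
\tfrac12\pi_*\bigl(\tilde L_0(p^+-\tilde\epsilon^2)\bigr)=0 .
\]
For the lower sign we get
\[
\tfrac12\pi_*\bigl(\tilde L_0(p^+-\tilde\epsilon^2)\bigr)+2\pi_*(\tilde\epsilon\tilde L_0^2)+2c_1(I_h)=0 .
\]
Taking $L_0=0$ shows that $c_1(I_h)=0$. Hence $\pi_*(\tilde\epsilon\tilde L_0^2)=0$ for all $L_0\perp\epsilon$. Polarization completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B2}]
Since $\pi_*e=25\ne0$, the map $\pi^*$ is injective. So every class in $H^2(X)$ lifts to $\X$, and the Leray--Hirsch theorem applies.

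Fix $L\perp\epsilon$ with $L^2\ne0$. There is a unique lift $\tilde\epsilon$ with $\pi_*(\tilde\epsilon\tilde L^2)=0$. On the pullback of the family to any closed oriented surface, it agrees with the lift of Lemma~\ref{l:surf}. Classes in $H^2(B)$ are detected by such surfaces. Hence \eqref{e:two} holds over $B$.

Choose lifts $y_1,\dots,y_{22}$ of a basis of $\epsilon^\perp$, normalized by $\pi_*(\tilde\epsilon^2y_i)=0$. Then $1,\tilde\epsilon,\tilde\epsilon^2,y_1,\dots,y_{22}$ is a basis of $H^*(\X)$ over $H^*(B)$.

For the pairing $(a,a')\mapsto\pi_*(aa')$, the degree four class $\tilde\epsilon y_i$ is orthogonal to $1$, to $\tilde\epsilon$ and to all $y_j$. Expanding in the basis, we find $\tilde\epsilon y_i=\pi^*b_i$ for some $b_i\in H^4(B)$. Then
\[
b_iy_j=\tilde\epsilon y_iy_j=b_jy_i ,
\]
and taking $j\ne i$ shows that $b_i=0$. So $\tilde\epsilon y_i=0$ for all $i$.

Let $\mathcal A$ be the orthogonal complement of the $y_i$. It contains all powers of $\tilde\epsilon$. Since the matrix $\pi_*(y_iy_j)$ is invertible, $\mathcal A$ is free on $1,\tilde\epsilon,\tilde\epsilon^2$. Thus $\mathcal A$ is the subalgebra generated by $\tilde\epsilon$. By \eqref{e:two}, $p^+\in\mathcal A$.

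The $4\times4$ matrix with entries $\pi_*\bigl((p^+)^i(p^+)^{j+1}\bigr)$ therefore factors through a free module of rank three over the commutative ring $H^{\mathrm{even}}(B)$. Its determinant $\mathcal D$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Let $X=K3\#\CPb$. Let $\Gamma$ be the image of $\Diff^+(X)$ in the automorphism group of the intersection form, and consider the fibration $B\Diff^+(X)\to B\Gamma$. By Theorem~\ref{t:B2}, $\mathcal D$ vanishes on its fiber. So $\mathcal D$ has positive filtration in the Serre spectral sequence. As a subgroup of an arithmetic group, $\Gamma$ has finite rational cohomological dimension. Hence $\mathcal D$ is nilpotent.

For the second assertion we construct a circle action with isolated fixed points. We record each tangent representation by its weights $(a,b)$, up to order and a common sign. The linear action on $\CP^2$ with weights $0,1,2$ has fixed points
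\[
(1,2),\quad(1,2),\quad(1,-1).
\]
The action with weights $0,1,3$ has fixed points
\[
(1,3),\quad(-1,2),\quad(2,3).
\]
Form the equivariant connected sum of the first with two copies of the second, joining each point $(1,2)$ to a point $(-1,2)$. This gives an action on $3\CP^2$.

Blowing up a fixed point $(1,-j)$ replaces it by $(j+1,-j)$ and $(1,-j-1)$. Do this for $j=1,\dots,20$. We get an action on $3\CP^2\#20\CPb$ whose fixed points are
\[
(j+1,-j)\ \ (1\le j\le20),\qquad(1,3)\text{ twice},\qquad(2,3)\text{ twice},\qquad(1,-21).
\]

Let $t$ generate $H^2(BS^1)$. For the associated family over $BS^1$, localization \cite{AB} gives
\[
\kappa_{(p^+)^{n+1}}=t^{2n}\sum\frac{(a+b)^{2n+2}}{ab}=t^{2n}\sum_{r\in\{1,16,25,400\}}w_r\,r^n ,
\]
where
\[
(w_1,w_{16},w_{25},w_{400})=\bigl(-\tfrac{20}{21},\ \tfrac{32}3,\ \tfrac{25}3,\ -\tfrac{400}{21}\bigr).
\]
So $\mathcal D$ pulls back to
\[
t^{24}\prod_rw_r\prod_{r<r'}(r-r')^2 ,
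\]
which is not nilpotent in $\Q[t]$.
\end{proof}

\section{Appendix: Compactness}\label{s:app}

This section proves Proposition~\ref{p:cpt}. Once the nonlocal terms are controlled, the argument is the standard one of \cite[\S4.4]{DK}. We may assume that the base points converge, and we trivialize the family near the limit. All bounds below are uniform along the sequence.

\emph{Step 1: global bounds.} Kato's inequality gives
\[
|s_\theta|\le(d^*d+1)^{-1}|\theta(\Phi_1)| .
\]
Since $\Phi$ is bounded in $L^2$, each $s_\theta$ is bounded in $L^p$ for all $p<\infty$. Pairing its defining equation with $s_\theta$ bounds $\nabla_As_\theta$ in $L^2$. Thus the equations read
\[
D\Phi=r,\qquad F^+=\mu(\Phi)+r',
\]
where $r$ and $r'$ are bounded in every $L^p$ with $p<\infty$.

Multiply \eqref{e:W} by $|\Phi|^2$ and integrate by parts. The left side is at most
\[
\tfrac12\int|\Phi|^2|\nabla\Phi|^2+C\int|r|^2|\Phi|^2 .
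\]
By Lemma~\ref{l:alg}, the right side is at least
\[
\int|\Phi|^2|\nabla\Phi|^2+c\int|\Phi|^6-C\int(1+|r'|)|\Phi|^4 .
\]
H\"older's inequality now bounds $\Phi$ in $L^6$. Hence $F^+$ is bounded in $L^3$, and $a_1,a_2$ are bounded in $L^3_1$. Integrating \eqref{e:W} itself bounds $\nabla\Phi$ in $L^2$.

By the Chern--Weil formula, $\|F_A\|^2-2\|F_A^+\|^2$ is a positive multiple of $c_2(E)\le k$. So $F_A$ is bounded in $L^2$, and $c_2(E)$ is bounded below. We pass to a subsequence on which $c_2(E)=l$ is constant.

\emph{Step 2: convergence away from a finite set.} After passing to a subsequence, the measures $|F_A|^2$ converge. Let $\Sigma$ be the finite set where the limit has an atom of mass at least a small threshold. On small balls away from $\Sigma$, Uhlenbeck's theorem \cite{U1} gives a gauge in which the connection form $a$ is coclosed and small in $L^4$. For a cutoff function $\chi$, the equation $d^+a=F_A^+-(a\wedge a)^+$ gives
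\[
\|\chi a\|_{L^3_1}\le C\bigl(1+\|a\|_{L^4}\|\chi a\|_{L^{12}}\bigr).
\]
Since $L^3_1\subset L^{12}$, the last term can be absorbed. So $a$ is locally bounded in $L^3_1$.

Now treat the $s_\theta$ as additional unknowns, satisfying the local equations
\[
(\nabla_A^*\nabla_A+1)s_\theta=\theta(\Phi_1).
\]
Together with \eqref{e:pert}, these form an elliptic system. The bounds above are subcritical, so bootstrapping gives local bounds on all derivatives. Patch the gauges as in \cite[\S4.4.2]{DK} and take a diagonal subsequence. Then the $\bc_n$ and all $s_\theta$, $\theta\in\Theta$, converge in $C^\infty_{\mathrm{loc}}(X\setminus\Sigma)$.

\emph{Step 3: the limit.} The limiting connection has curvature in $L^2$. By \cite[Theorem 2.1]{U2}, it extends to an $L^2_1$ connection on a bundle $E'$ over $X$. Near each point of $\Sigma$, we may take its connection form to be coclosed and small in $L^4$.

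The limiting $\Phi$ and $s_\theta$ lie in $L^2_1$. They satisfy their equations weakly across $\Sigma$, because points have zero capacity. The operator
\[
a'\mapsto(d^*a',\ d^+a'+(a\wedge a')^+)
\]
is a small perturbation of an elliptic operator, both from $L^2_1$ to $L^2$ and from $L^3_1$ to $L^3$. Since $F^+\in L^3$, it follows that $a\in L^3_1$ locally. Bootstrapping shows that the limit is smooth.

The operator $\nabla_A^*\nabla_A+1$ is invertible. So the limit of $s_\theta$ is the section $s_\theta$ of the limiting configuration $\bc$. Hence $\bc$ solves \eqref{e:pert} for $\rho$.

\emph{Step 4: the mode of convergence.} By Step 1, the integrand of each $g_m$ is bounded in $L^{3/2}$. It converges almost everywhere, so it converges in $L^1$. Therefore $g_m(\bc_n)\to g_m(\bc)$ for every $m$. In particular $\Phi_1\ne0$ in the limit.

For the same reason, $\|F_A^+\|^2$ converges. The Chern--Weil formula then shows that $c_2(E')\le l$, with strict inequality if $\Sigma$ is nonempty. So $\bc_n\to\bc$ in $\bar\cC$. If $c_2(E')=l$, then $\Sigma$ is empty and the convergence is smooth.

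Finally, suppose that the $\bc_n$ are split. Then $F_\cL$ is a closed form that is bounded in $L^2$ and whose self-dual part is bounded in $L^3$. By the Calder\'on--Zygmund inequality it is bounded in $L^3$. So the curvature does not concentrate, and $\Sigma$ is empty. \qed

\end{document}
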